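\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,paralist}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title[Prescribable Tverberg partitions]{Prescribable Tverberg partitions for\\ every intersection multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Tverberg admissible-prescribable problem asks for which $d_1\le\dots\le d_r$ every continuous map from a sufficiently large simplex to $\R^d$ identifies points from $r$ pairwise disjoint faces of these dimensions. We solve it for all $r$ and $d$. If $q$ is the least prime power with $q\ge r$, then the condition is $d_i\ge\lfloor((q-1)d+i-1)/q\rfloor$ for all~$i$. This completes results of Frick and of Blagojevi\'c, Frick, and Sadovek, and determines the exact range of the $r$-fold van Kampen--Flores theorem for large complexes. Our constructions do not use the $r$-fold Whitney trick and need no codimension assumption. They also show that the topological Tverberg conjecture fails in all dimensions $d\ge 6$ for every $r$ that is not a prime power.
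\end{abstract}

\maketitle

\section{Introduction}

Every $k$-dimensional simplicial complex embeds into $\R^{2k+1}$, and the examples of van Kampen and Flores show that $\R^{2k}$ is not enough. Tverberg-type theory asks similar questions about $r$-fold intersections. A \emph{Tverberg partition} for a map $f$ from a simplicial complex to $\R^d$ consists of $r$ pairwise disjoint faces whose images have a common point. Every affine map from the simplex $\Delta_{(r-1)(d+1)}$ to $\R^d$ has one~\cite{tverberg}, and so does every continuous map if $r$ is a prime power~\cite{bss,ozaydin}. The topological Tverberg conjecture claimed this for all~$r$. It was disproved by combining work of \"Ozaydin~\cite{ozaydin}, the $r$-fold Whitney trick of Mabillard and Wagner~\cite{mw1}, and the constraint method of Gromov~\cite{gromov} and of Blagojevi\'c, Frick, and Ziegler~\cite{bfz1,bfz2}.

The admissible-prescribable problem, which goes back to Bacher (see~\cite{bfz1}), asks which dimensions $d_1\le\dots\le d_r$ can be prescribed for the faces of a Tverberg partition once the simplex is large enough. The AP conjecture predicted that the obstructions visible for affine maps are the only ones. Frick~\cite{frick} disproved it by showing that continuous maps force $d_1\ge\frac{r-1}{r}(d-1)$. Recently Blagojevi\'c, Frick, and Sadovek~\cite{bfs} solved the problem in the two ranges where a Whitney trick is available: for $d_r\le\frac{rd-3}{r+1}$, and for $d_r\le d-2$ with $\sum d_i=(r-1)d$. On the positive side, Joji\'c, Vre\'cica, and \v Zivaljevi\'c~\cite{jvz} proved that for a prime power $q$ one can prescribe $q$ dimensions that sum to $(q-1)d$ and differ by at most one. For $r\le q$ one can then keep the $r$ smallest of these faces.

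We show that nothing more can be prescribed, for any $r$ and any~$d$; see Theorem~\ref{thm:main}:

\begin{theorem*}
Let $r\ge2$ and $d\ge1$, and let $q$ be the least prime power with $q\ge r$. A tuple $d_1\le\dots\le d_r$ is prescribable for continuous maps to $\R^d$ if and only if
\[
d_i\ \ge\ \Big\lfloor\frac{(q-1)d+i-1}{q}\Big\rfloor\qquad\text{for all } i=1,\dots,r.
\]
\end{theorem*}

If $r$ is not a prime power, this threshold cannot be detected by the usual test map on the $r$-fold deleted product, since an equivariant map to the test sphere exists for all $d\ge2$~\cite{aks}. Our replacement for the deleted product criterion takes all multiplicities $n\ge r$ into account at once. It also works in low dimensions. Counterexamples to the topological Tverberg conjecture were constructed for $d\ge 2r+1$ by Avvakumov, Mabillard, Skopenkov, and Wagner~\cite{amsw}, and we know of no earlier one with $d<2r$. We obtain a dimension that does not depend on~$r$; see Theorem~\ref{thm:six}:

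\begin{theorem*}
The topological Tverberg conjecture fails for all $d\ge6$ and all $r$ that are not prime powers.
\end{theorem*}

The paper contains the following further results:
\begin{compactitem}
\item A tuple with $\sum d_i=(r-1)d$, the case considered in~\cite{frick}, is prescribable if and only if $d_r\le d_1+1$ and either $r$ is a prime power or $d\le r$; see Corollary~\ref{cor:critical}.
\item For prime powers $r$ the criterion of~\cite{bfs} holds without codimension assumptions; see Corollary~\ref{cor:pp}.
\item For all $r$ and $k$ we find the least $d$ such that every $k$-dimensional complex maps to $\R^d$ without a Tverberg partition; see Corollary~\ref{cor:vkf}. This improves a bound of Avvakumov, Karasev, and Skopenkov~\cite{aks}.
\end{compactitem}

\section{The classification of prescribable tuples}\label{sec:class}

All simplicial complexes are finite and all maps are continuous. The \emph{support} of a point is the smallest face containing it. Throughout, $r\ge2$ is the number of faces in a Tverberg partition, and $q$ is the least prime power with $q\ge r$.

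A tuple of integers $0\le d_1\le\dots\le d_r$ is \emph{Tverberg prescribable} in dimension $d\ge1$ if there is an $N$ such that every map $\Delta_N\longrightarrow\R^d$ has a Tverberg partition $\sigma_1,\dots,\sigma_r$ with $\dim\sigma_i\le d_i$ for all~$i$. Asking for $\dim\sigma_i=d_i$ gives the same notion, since in a larger simplex faces can be filled up with unused vertices. The tuple is \emph{balanced} if $d_r\le d_1+1$. Following~\cite{bfs}, it is \emph{admissible} if $\sum d_i\ge(r-1)d$ and $\lfloor d/2\rfloor\le d_i\le d$ for all~$i$. For affine maps every admissible tuple can be prescribed, as a consequence of work of P\'or~\cite{por}; see~\cite{bfs,frick}.

Define
\[
b_i=\Big\lfloor\frac{(q-1)d+i-1}{q}\Big\rfloor=d-\Big\lceil\frac{d-i+1}{q}\Big\rceil\qquad\text{for } i=1,\dots,q.
\]
Then $(b_1,\dots,b_q)$ is the unique balanced $q$-tuple with sum $(q-1)d$, and $b_i\le d$ for all~$i$. The closest earlier results for continuous maps are the following three.

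\begin{theorem}[Joji\'c, Vre\'cica, and \v Zivaljevi\'c~{\cite[Theorem~1.2]{jvz}}]\label{thm:jvz}
For every map $\Delta_{(q-1)(d+2)}\longrightarrow\R^d$ there are $q$ pairwise disjoint faces, of dimensions at most $b_1,\dots,b_q$, whose images have a common point.
\end{theorem}

\begin{theorem}[Frick~\cite{frick}]\label{thm:frick}
Every Tverberg prescribable tuple satisfies $d_1\ge\frac{r-1}{r}(d-1)$.
\end{theorem}

\begin{theorem}[Blagojevi\'c, Frick, and Sadovek~{\cite[Theorem~1.4]{bfs}}]\label{thm:bfs}
Let $d\ge5$ and let $(d_1,\dots,d_r)$ be admissible. Assume that $d_r\le\frac{rd-3}{r+1}$, or that $d_r\le d-2$ and $\sum d_i=(r-1)d$. If $r$ is not a prime power, or if $\sum\min\{d_i,d_1+1\}<(r-1)d$, then the tuple is not Tverberg prescribable.
\end{theorem}

Our main result contains Theorems~\ref{thm:frick} and~\ref{thm:bfs} and decides all remaining cases.

\begin{theorem}\label{thm:main}
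Let $r\ge2$ and $d\ge1$. A tuple $0\le d_1\le\dots\le d_r$ is Tverberg prescribable in dimension $d$ if and only if $d_i\ge b_i$ for all $i=1,\dots,r$.
\end{theorem}

The essential inequality is $d_1\ge b_1$. We state it separately and prove it in Section~\ref{sec:small}.

\begin{theorem}\label{thm:small}
Let $k\ge0$ and $q(k+1)\le(q-1)d$. For every simplex $\Delta$ there is a map $\Delta\longrightarrow\R^d$ for which no Tverberg partition contains a face of dimension at most~$k$.
\end{theorem}

We will use the coordinates of the barycentric subdivision. Every $x\in\Delta_N$ can be written as
\begin{equation}\label{eq:bary}
x=\sum_{j=0}^N t_j(x)\,\widehat\tau_j,
\end{equation}
where $\tau_0\subset\dots\subset\tau_N$ are faces with $\dim\tau_j=j$, the $\widehat\tau_j$ are their barycenters, and the convex coefficients $t_j$ are continuous functions of~$x$. If $t_j(x)>0$, then $\tau_j$ is contained in the support of~$x$. The $k$-skeleton of $\Delta_N$ is the set where $t_j=0$ for all $j>k$.

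\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:small}]
If $d_i\ge b_i$ for all $i\le r$, apply Theorem~\ref{thm:jvz} and keep the first $r$ faces.

Now suppose that $d_i<b_i$ for some $i\le r$, so that $q(d_i+1)\le(q-1)d+i-1$. For every $N$ we construct a map $f\colon\Delta_N\longrightarrow\R^d$ for which no Tverberg partition contains $i$ faces of dimension at most~$d_i$. For $i=1$ this is Theorem~\ref{thm:small}. If $d_i\le i-2$, take a generic affine map to $\R^{d_i+1}\subseteq\R^d$; the images of $i$ pairwise disjoint faces of positive codimension do not meet there. So let $i\ge2$ and $k=d_i-i+1\ge0$. Then
\[
q(k+1)\le(q-1)(d-i+1).
\]
Let $\Delta$ be the simplex that has one vertex $e_\tau$ for each nonempty face $\tau$ of~$\Delta_N$. Theorem~\ref{thm:small} gives a map $f'\colon\Delta\longrightarrow\R^{d-i+1}$ for which no Tverberg partition contains a face of dimension at most~$k$.

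Let $\ell\colon\Delta_N\longrightarrow\R^{i-1}$ be a generic affine map. It does not identify $i$ points with pairwise disjoint supports in the $(i-2)$-skeleton, and this skeleton is the zero set of $s=\sum_{j\ge i-1}t_j$. By compactness there is an $\varepsilon>0$ such that among any $i$ points of $\Delta_N$ with pairwise disjoint supports and the same image under $\ell$, one satisfies $s\ge\varepsilon$. In the notation of~\eqref{eq:bary}, let $\pi(x)\in\Delta$ be obtained from
\[
\max\Big\{0,1-\frac{s(x)}{\varepsilon}\Big\}\sum_{j\le i-2}t_j(x)\,e_{\tau_j}+\sum_{j\ge i-1}t_j(x)\,e_{\tau_j}
\]
by dividing by the sum of the coefficients, which is positive. The map $\pi$ sends points with disjoint supports to points with disjoint supports. If $x$ lies in the $d_i$-skeleton and $s(x)\ge\varepsilon$, then $\pi(x)$ lies in the $k$-skeleton of~$\Delta$.

Put $f=(\ell,f'\circ\pi)$. Suppose that $f(x_1)=\dots=f(x_r)$ for points with pairwise disjoint supports, and that $x_1,\dots,x_i$ lie in the $d_i$-skeleton. One of these $i$ points satisfies $s\ge\varepsilon$. Thus the supports of $\pi(x_1),\dots,\pi(x_r)$ form a Tverberg partition for $f'$ with a face of dimension at most $k$, a contradiction.
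\end{proof}

\begin{corollary}\label{cor:critical}
A tuple with $\sum d_i=(r-1)d$ is Tverberg prescribable if and only if it is balanced and either $r$ is a prime power or $d\le r$.
\end{corollary}

\begin{proof}
We have $b_1+\dots+b_r=(q-1)d-\sum_{i>r}b_i\ge(r-1)d$. Equality means that $b_i=d$ for all $r<i\le q$, that is, $q=r$ or $d\le r$. In that case $(b_1,\dots,b_r)$ is both the only prescribable tuple and the only balanced tuple with sum $(r-1)d$. Otherwise every prescribable tuple has a larger sum.
\end{proof}

\begin{corollary}\label{cor:pp}
If $r$ is a prime power, then $(d_1,\dots,d_r)$ is Tverberg prescribable if and only if $\sum\min\{d_i,d_1+1\}\ge(r-1)d$.
\end{corollary}

\begin{proof}
Since $b_i\le b_1+1$, we have $d_i\ge b_i$ for all $i$ if and only if $\min\{d_i,d_1+1\}\ge b_i$ for all~$i$. Of two balanced $r$-tuples, one dominates the other entrywise if and only if its sum is at least as large.
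\end{proof}

A map without Tverberg partitions is called an \emph{almost $r$-embedding}. For prime powers $r$, the generalized van Kampen--Flores theorem of Sarkaria~\cite{sarkaria} and Volovikov~\cite{volovikov} shows that general position gives the best dimension for almost $r$-embeddings of all $k$-dimensional complexes. For other $r$, Avvakumov, Karasev, and Skopenkov~\cite{aks} showed that $d=k+\lceil\frac{k+3}{r}\rceil$ suffices, using the metastable deleted product criterion~\cite{mw2,skopenkov}. The optimal dimension is as follows.

\begin{corollary}\label{cor:vkf}
Let $k\ge0$ and $d\ge1$. Every $k$-dimensional complex has an almost $r$-embedding into $\R^d$ if and only if
$d\ge k+\big\lceil\frac{k+1+q-r}{q-1}\big\rceil$.
\end{corollary}

\begin{proof}
The first condition says that $(k,\dots,k)$ is not Tverberg prescribable. By Theorem~\ref{thm:main} this means $k<b_r$, that is, $q(k+1)\le(q-1)d+r-1$.
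\end{proof}

\begin{problem}
Given a Tverberg prescribable tuple, what is the least $N$ for which it can be prescribed for all maps $\Delta_N\longrightarrow\R^d$? By Theorems~\ref{thm:jvz} and~\ref{thm:main} it is at most $(q-1)(d+2)$.
\end{problem}

\section{Connectivity bounds for spaces of rays}\label{sec:rays}

Our maps are built in two steps. We first fold a $k$-dimensional complex $K$ onto a single simplex by a map $g\colon K\longrightarrow\Delta_k$. We then attach to each $x\in K$ a ray
\[
\{(g(x),\,u(x)+t\,v(x),\,t)\: |\: t\ge h(x)\}\ \subseteq\ \Delta_k\times\R^a\times\R .
\]
One may think of a particle in $\R^a$ that is born at time $h(x)$ and moves with constant velocity. Over each point of $\Delta_k$ there are finitely many particles. We need to control the positions of a set of particles at the moment when the last of them is born. In this section we show that, in a range of dimensions and up to homotopy, these positions can be chosen independently for different sets. The related problem of lifting a finite-to-one map to an embedding, without rays, was studied by Melikhov~\cite{melikhov}.

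A map is \emph{$k$-connected} if it is bijective on $\pi_j$ for $j<k$ and surjective on~$\pi_k$. We repeatedly use general position in the following form: removing a relatively closed semialgebraic set of codimension at least $m$ from a contractible open subset of a Euclidean space leaves an $(m-2)$-connected space.

Fix integers $a\ge1$, $m\ge3$, and $0\le k\le 2m-3$. For a finite set $F$ let $E(F)$ be the vector space of triples of functions $h\colon F\longrightarrow\R$ and $u,v\colon F\longrightarrow\R^a$. For nonempty $S\subseteq F$ define
\[
\varphi_S\colon E(F)\longrightarrow(\R^a)^S,\qquad (h,u,v)\longmapsto\big(u+(\max\nolimits_S h)\,v\big)\big|_S .
\]
Let $\F$ be a family of nonempty subsets of $F$ that is closed under taking supersets. Suppose that for each $S\in\F$ we are given a closed semialgebraic set $B(S)\subseteq(\R^a)^S$ of forbidden positions, with complement~$Y(S)$. Consider the conditions:
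\begin{compactenum}[(A)]
\item Each $B(S)$ has codimension at least $m$.
\item For all $S,T\in\F$, the set of $w\in(\R^a)^F$ with $w|_S\in B(S)$, $w|_T\in B(T)$, and $w|_{S\cup T}\notin B(S\cup T)$ has codimension at least $k+1$.
\end{compactenum}

\begin{lemma}\label{lem:indep}
Assume \textup{(A)} and \textup{(B)}, and let $X=\bigcap_{S\in\F}\varphi_S^{-1}(Y(S))\subseteq E(F)$. Then the map $(\varphi_S)_{S\in\F}\colon X\longrightarrow\prod_{S\in\F}Y(S)$ is $k$-connected.
\end{lemma}

\begin{proof}
We use induction on $|\F|$. For $\F=\emptyset$ both spaces are contractible. Otherwise let $T$ be an inclusion-minimal member of~$\F$. The family $\F'=\F\setminus\{T\}$ satisfies the same hypotheses, and none of its members is contained in~$T$. Let $X_1\supseteq X$ be the space associated with~$\F'$. By induction it suffices to show that
\begin{equation}\label{eq:step}
(\mathrm{incl},\varphi_T)\colon X\longrightarrow X_1\times Y(T)
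\end{equation}
is $k$-connected.

Put $t=\max_Th$ and $w=u+tv$. The map $(h,u,v)\mapsto(h,w,v)$ is a semialgebraic homeomorphism of $E(F)$, and in the new coordinates
\[
\varphi_T=w|_T,\qquad \varphi_S=\big(w+(\max\nolimits_Sh-t)\,v\big)\big|_S .
\]
Call $S\in\F'$ \emph{tied} at a point $(h,w,v)$ if $h\le t$ on $S$ and $h(x)=t$ for some $x\in S\cap T$. This is a closed condition, and it implies $\varphi_S=w|_S$. Let $O$ be the set of points at which $w|_S\in Y(S)$ for every tied~$S$. Then $O$ is open and contains~$X_1$. Let $X_2\subseteq O$ be the open subset where $w|_T\in Y(T)$, so that $X=X_1\cap X_2$.

For all $x\notin T$ increase $h(x)$ linearly to $\max\{h(x),t+1\}$, keeping $h|_T$, $w$, and $v$ fixed. No set becomes tied during this deformation, so it preserves $O$ and~$X_2$. On the convex set where $h\ge t+1$ outside of $T$ no member of $\F'$ is tied. Hence this convex set lies in $O$, and the deformation retracts $O$ onto it. It follows that $O$ is contractible and that $\varphi_T\colon X_2\longrightarrow Y(T)$ is a homotopy equivalence.

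We claim that $O\setminus(X_1\cup X_2)$ has codimension at least $k+2$. At a point of this set we have $w|_T\in B(T)$, and $\varphi_S\in B(S)$ for some $S\in\F'$. There are two cases.
\begin{compactitem}
\item Suppose $\max_Sh\ne t$. For fixed $h$ and $w$, the condition $\varphi_S\in B(S)$ has codimension at least $m$ in the variables~$v$. Together with the condition on $w|_T$ this gives codimension at least $2m\ge k+2$.
\item Suppose $\max_Sh=t$. Then $w|_S\in B(S)$. Since the point lies in $O$, the set $S$ is not tied, so $h(x)=t$ for some $x\notin T$. This is a condition of codimension one on~$h$. The set $S\cup T\in\F'$ is tied, so $w|_{S\cup T}\notin B(S\cup T)$. By (B), $w$ lies in a set of codimension at least $k+1$.
\end{compactitem}
This proves the claim. Thus $X_1\cup X_2$ is $k$-connected, and by the Mayer--Vietoris sequence
\[
\widetilde H_j(X)\longrightarrow\widetilde H_j(X_1)\oplus\widetilde H_j(Y(T))
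\]
is bijective for $j<k$ and surjective for $j=k$.

By (A), each of $X$, $X_1$, and $Y(T)$ is the complement of a closed semialgebraic set of codimension at least $m$ in a Euclidean space. These spaces are therefore $(m-2)$-connected, and in particular simply connected. By the K\"unneth formula the direct sum above equals $\widetilde H_j(X_1\times Y(T))$ for $j\le2m-3$. Whitehead's theorem now shows that \eqref{eq:step} is $k$-connected.
\end{proof}

Next we let the set $F$ vary. Let $g\colon K\longrightarrow\Delta_k$ be a simplicial map that is injective on each face. For a nonempty face $\alpha$ of $\Delta_k$ let $F_\alpha$ be the set of faces $\sigma$ of $K$ with $g(\sigma)=\alpha$. Call $S\subseteq F_\alpha$ a \emph{large set over $\alpha$} if it contains $r$ pairwise disjoint faces. For $\alpha'\subseteq\alpha$ there is a restriction map $F_\alpha\longrightarrow F_{\alpha'}$, which sends $\sigma$ to its face over~$\alpha'$. It need not be injective, but it sends disjoint faces to disjoint faces, and hence large sets to large sets.

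Let $P$ be the poset of all large sets, where $S'\le S$ if $S'$ is the image of $S$ under a restriction map. In that case we regard functions on $S'$ as functions on $S$ by composing with the surjection $S\longrightarrow S'$. Thus $(\R^a)^{S'}\subseteq(\R^a)^S$.

Suppose that closed semialgebraic sets $B(S)$ with complements $Y(S)$ are given for all $S\in P$, subject to:
\begin{compactenum}[(A)]
\setcounter{enumi}{2}
\item If $S'\le S$, then $Y(S')\subseteq Y(S)$.
\end{compactenum}
A \emph{coherent family} consists of a map $H_S\colon\alpha\longrightarrow Y(S)$ for each $\alpha$ and each large set $S$ over $\alpha$, such that $H_S$ extends $H_{S'}$ whenever $S'\le S$. No relation is required between different large sets over the same face, even if one contains the other.

\begin{theorem}\label{thm:rays}
Let $m\ge3$ and $k\le2m-3$. Assume \textup{(C)}, assume \textup{(A)} and \textup{(B)} for the large sets over each face of $\Delta_k$, and assume that a coherent family exists. Then there are maps $h\colon K\longrightarrow\R$ and $u,v\colon K\longrightarrow\R^a$ with the following property. If $x_1,\dots,x_r\in K$ have pairwise disjoint supports $\sigma_1,\dots,\sigma_r$, if $g(x_1)=\dots=g(x_r)$, and if $t=\max_ih(x_i)$, then the function $\sigma_i\mapsto u(x_i)+t\,v(x_i)$ lies in $Y(\{\sigma_1,\dots,\sigma_r\})$.
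\end{theorem}

\begin{proof}
Let $\varphi_\alpha\colon X_\alpha\longrightarrow Y_\alpha=\prod_SY(S)$ be the $k$-connected map that Lemma~\ref{lem:indep} provides for the family of large sets over~$\alpha$. For $\alpha'\subseteq\alpha$, composition with the restriction map gives a linear map $E(F_{\alpha'})\longrightarrow E(F_\alpha)$. If $S$ restricts to $S'$, then this linear map followed by $\varphi_S$ equals~$\varphi_{S'}$. By (C) we obtain maps $X_{\alpha'}\longrightarrow X_\alpha$ and $Y_{\alpha'}\longrightarrow Y_\alpha$. They are compatible with composition and commute with the maps~$\varphi_\alpha$. The coherent family defines maps $H_\alpha\colon\alpha\longrightarrow Y_\alpha$ that are compatible with them.

By induction on $\dim\alpha$ we construct compatible maps $s_\alpha\colon\alpha\longrightarrow X_\alpha$, together with compatible homotopies from $\varphi_\alpha\circ s_\alpha$ to~$H_\alpha$. The data for the proper faces of $\alpha$ glue to a map $\partial\alpha\longrightarrow X_\alpha$ and a homotopy from its composite with $\varphi_\alpha$ to $H_\alpha|_{\partial\alpha}$. Both extend over $\alpha$, because $\varphi_\alpha$ is $k$-connected and $\dim\alpha\le k$.

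For a point $x$ of a face $\sigma\in F_\alpha$, let $(h(x),u(x),v(x))$ be the value of $s_\alpha(g(x))\in E(F_\alpha)$ at~$\sigma$. By compatibility this does not depend on the choice of $\sigma$, so it defines continuous maps on~$K$. Given $x_1,\dots,x_r$ as in the statement, let $\alpha$ be the support of $y=g(x_1)$. Then $S=\{\sigma_1,\dots,\sigma_r\}$ is a large set over $\alpha$, and the function in question is $\varphi_S(s_\alpha(y))\in Y(S)$.
\end{proof}

Coherent families will be assembled from equivariant maps. The next lemma is \"Ozaydin's transfer argument~\cite{ozaydin}, applied to the stable cohomotopy Euler class (compare~\cite{kw}) in place of the primary obstruction. For the usual representation spheres, versions with no bound on the dimension were proved in~\cite{aks,ak}. We need other targets.

\begin{lemma}\label{lem:transfer}
Let $n\ge2$ not be a prime power and let $m\ge3$. Let $U\subseteq(\R^a)^n$ be open, $\Sym_n$-invariant, and $(m-2)$-connected. Suppose that for each $1\le j\le n/2$ some point of $U$ is fixed by $\Sym_j\times\Sym_{n-j}$. Then every finite free $\Sym_n$-CW-complex $Z$ of dimension at most $2m-3$ has an equivariant map to~$U$.
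\end{lemma}

\begin{proof}
Write $G=\Sym_n$. Let $SU$ be the unreduced suspension of $U$, based at the south pole. Let $\mathbf E=\Sigma^\infty SU$ and $Q=\Omega^\infty\mathbf E$, with $G$ acting through~$U$. The groups $\mathbf E^j(Z)=\pi_{-j}\mathrm{Map}(Z_+,\mathbf E)^G$ form a cohomology theory on finite free $G$-complexes, and $\mathbf E^0(Z)$ is the set of equivariant homotopy classes of maps $Z\longrightarrow Q$. Let $e\in\mathbf E^0(Z)$ be the class of the constant map to the north pole. We show that $e=0$.

Let $p$ be a prime, and let $j\ge1$ be the largest power of $p$ dividing~$n$. Then $j\le n/2$, and by Lucas' theorem the index $\binom nj$ of $\Gamma=\Sym_j\times\Sym_{n-j}$ is not divisible by~$p$. The meridian through a $\Gamma$-fixed point of $U$ shows that $e$ lies in the kernel of the pullback $\mathbf E^0(Z)\longrightarrow\mathbf E^0(G/\Gamma\times Z)$. There is a transfer in the opposite direction, induced by
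\[
\mathrm{Map}(G/\Gamma_+,\mathbf E)\longleftarrow G/\Gamma_+\wedge\mathbf E\longrightarrow\mathbf E .
\]
Here the left arrow is equivariant and is an equivalence of underlying spectra, so it induces an isomorphism on free complexes. Pullback followed by transfer is an endomorphism of the cohomology theory, and for $Z=G$ it is multiplication by~$\binom nj$. By induction over cells and the five lemma, it becomes an isomorphism for every $Z$ after localizing at~$p$. So $e$ vanishes after localizing at any prime, and hence $e=0$.

A null-homotopy of $e$ is an equivariant map from $Z$ to the space $\Pi$ of paths in $Q$ from the south pole to the north pole. Sending a point to its meridian is an equivariant map $U\longrightarrow\Pi$. Nonequivariantly it is equivalent to the stabilization map $U\longrightarrow\Omega^\infty\Sigma^\infty U$, so it is $(2m-3)$-connected by the Freudenthal suspension theorem. Since $Z$ is free and $\dim Z\le2m-3$, the map $Z\longrightarrow\Pi$ lifts to $U$ up to equivariant homotopy, one orbit of cells at a time.
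\end{proof}

We fix notation for both applications. If $S$ is a large set over $\alpha$, then $P_{\le S}$ is isomorphic to the face poset of~$\alpha$. We identify its order complex with $\alpha$ by barycentric subdivision, and write a point of $\alpha$ as
\begin{equation}\label{eq:point}
\xi=\lambda_0S_0+\dots+\lambda_lS_l,\qquad S_0<\dots<S_l\le S,\quad\lambda_i>0,\quad\textstyle\sum\lambda_i=1 .
\end{equation}
Let $P_n\subseteq P$ consist of the large sets with exactly $n$ elements. Let $\Lambda_n(\xi)$ be the sum of those $\lambda_i$ with $S_i\in P_n$. If it is positive, let $\xi_n$ be the point of the order complex $|P_n|$ obtained by keeping only these terms and normalizing.

Restriction maps between members of $P_n$ are bijections. So the members of $P_n$ equipped with a numbering of their elements form a poset $\widetilde P_n$, whose order complex is a free $\Sym_n$-complex of dimension at most $k$ with quotient~$|P_n|$. Suppose that an equivariant map $|\widetilde P_n|\longrightarrow U\subseteq(\R^a)^n$ is given. Evaluating it at a lift of $\xi_n$ yields a function $S_i\longrightarrow\R^a$ for each $S_i\in P_n$ in~\eqref{eq:point}. This function does not depend on the lift, and it lies in $U$ under any numbering of~$S_i$. Regarded as a function on $S$ it does not depend on $i$ either, and we denote it by~$G_n(\xi)$. The map $G_n$ is continuous and bounded on the part of $\alpha$ where $\Lambda_n>0$.

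\section{Tverberg partitions without small faces}\label{sec:small}

To prove Theorem~\ref{thm:small} we forbid that all particles of a large set are in the same place. A coherent family then has to be found on large sets of all sizes $n\ge r$. Lemma~\ref{lem:transfer} handles the sizes $n<q$, and a dimension count handles the sizes $n\ge q$. This is how the next prime power enters.

We need that $q$ is close to~$r$. If $r$ is not a prime power, then
\begin{equation}\label{eq:gap}
3q<4r .
\end{equation}
For $r\ge25$ this follows from Nagura's theorem~\cite{nagura} that there is a prime between $r$ and~$6r/5$. The remaining values are $r=6,10,12,14,15,18,20,21,22,24$, with $q=7,11,13,16,16,19,23,23,23,25$. For $a\ge1$ and $k\le(q-1)a-1$, inequality~\eqref{eq:gap} and $q>r$ give
\begin{equation}\label{eq:range}
k\ \le\ 2(2r-q)a-3\ \le\ 2(r-1)a-3 .
\end{equation}

\begin{lemma}\label{lem:coherent}
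Let $r$ not be a prime power, let $0\le k\le(q-1)a-1$, and let $g\colon K\longrightarrow\Delta_k$ be simplicial and injective on each face. For each large set $S$ let $Y(S)$ be the set of nonconstant functions $S\longrightarrow\R^a$. Then a coherent family exists.
\end{lemma}

\begin{proof}
Put $\nu=2r-q+1$. For $r\le n<q$ let $U_n\subseteq(\R^a)^n$ be obtained by removing all $w$ for which there is a set of $\nu$ indices on which $w$ is constant and on which the first coordinate of $w$ attains its maximum. We have removed a finite union of closed polyhedral cones of codimension at least $(\nu-1)a=(2r-q)a\ge3$. By~\eqref{eq:gap} we have $n/2<\nu$. So for $1\le j\le n/2$ the point with $j$ entries equal to the first basis vector $e_1\in\R^a$ and $n-j$ entries equal to $0$ lies in~$U_n$. Since $n$ is not a prime power, Lemma~\ref{lem:transfer} and~\eqref{eq:range} give an equivariant map $|\widetilde P_n|\longrightarrow U_n$, and thus a map $G_n$ as at the end of Section~\ref{sec:rays}.

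First let $|S|<q$, and write $\xi$ as in~\eqref{eq:point}. For $i<j$ let $\chi_{ij}\colon S_j\longrightarrow\{0,1\}$ be the indicator function of those elements that are not alone in their fiber of $S_j\longrightarrow S_i$. Define
\[
H_S(\xi)=\sum_{n=r}^{q-1}\max\big\{0,\Lambda_n(\xi)-\tfrac12\big\}\,G_n(\xi)+c\,e_1,\qquad\text{where}\quad c=\sum_{i<j}\lambda_i\lambda_j\chi_{ij}\ge0 .
\]
These maps are continuous, and $H_S$ extends $H_{S'}$ for $S'\le S$. We have to check that $H_S(\xi)$ is nonconstant as a function on~$S_l$.

Let $A\subseteq S_l$ be the set of elements that are alone in their fiber of $S_l\longrightarrow S_0$. Then $|A|\ge2|S_0|-|S_l|\ge\nu$. The function $c$ vanishes on $A$, and $A$ maps injectively to every~$S_i$. At most one $\Lambda_n(\xi)$ exceeds~$\frac12$. If none does, then $|S_0|<|S_l|$. In this case $\chi_{0l}\ne0$, and $H_S(\xi)=c\,e_1$ is nonconstant. Otherwise $H_S(\xi)=\mu\,G_n(\xi)+c\,e_1$ for one $n$ and some $\mu>0$. If this function were constant, then $G_n(\xi)$ would be constant on~$A$. Since $c\ge0$, its first coordinate would also attain its maximum on~$A$. This contradicts $G_n(\xi)\in U_n$.

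For the large sets $S$ over $\alpha$ with $|S|\ge q$ we use induction on $\dim\alpha$. The maps $H_{S'}$ with $S'<S$ glue to a map $\partial\alpha\longrightarrow Y(S)$. The space $Y(S)$ is homotopy equivalent to a sphere of dimension $(|S|-1)a-1\ge k\ge\dim\alpha$, so this map extends over~$\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
For $r=q$ we recall Frick's construction~\cite{frick}. Take a generic affine map to $\R^{d-1}$, and use the distance to the $k$-skeleton as the last coordinate. If one of $r$ points with pairwise disjoint supports and the same image lies in the $k$-skeleton, then all of them do. General position excludes this, since the hypothesis says $r(d-1-k)>d-1$.

Now suppose that $r$ is not a prime power, and put $a=d-k-1$. The hypothesis becomes $k+1\le(q-1)a$; in particular $a\ge1$. Let $K$ be the barycentric subdivision of the $k$-skeleton of~$\Delta$. Let $g\colon K\longrightarrow\Delta_k\subseteq\R^k$ be the simplicial map that sends the barycenters of all $j$-faces to the $j$-th vertex. Let $B(S)$ be the space of constant functions $S\longrightarrow\R^a$, and let $m=(r-1)a\ge5$. By~\eqref{eq:range} we have $k\le2m-3$. Conditions (A) and (C) are clear. If $w$ is constant on $S$ and on $T$ but not on $S\cup T$, then $S$ and $T$ are disjoint, and such $w$ form a set of codimension at least~$2m$. This gives~(B). By Lemma~\ref{lem:coherent} we may apply Theorem~\ref{thm:rays}, and we obtain maps $h,u,v$ on~$K$.

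As in the prime power case, the last coordinate will grow as we leave the $k$-skeleton, but now we follow the rays. In the notation of~\eqref{eq:bary} let $s=\sum_{j>k}t_j$. For $s(x)<1$ let
\[
\rho(x)=\frac1{1-s(x)}\sum_{j\le k}t_j(x)\,\widehat\tau_j\ \in K .
\]
The map $\rho$ is the identity on $K$, and it sends points with disjoint supports in $\Delta$ to points with disjoint supports in~$K$. Choose $M>\max h-\min h$. For $s(x)\le\frac12$ put $t(x)=h(\rho(x))+2Ms(x)$ and
\[
f(x)=\big(g(\rho(x)),\ u(\rho(x))+t(x)\,v(\rho(x)),\ t(x)\big)\ \in\ \R^k\times\R^a\times\R=\R^d .
\]
Where $s=\frac12$, the last coordinate is at least $\min h+M$. By Tietze's theorem we can extend $f$ over $\{s\ge\frac12\}$ so that this bound holds on all of that set.

Suppose that $f(x_1)=\dots=f(x_r)$ for points with pairwise disjoint supports, and that $x_1$ lies in the $k$-skeleton. The common last coordinate is $t=h(x_1)<\min h+M$, so $s(x_i)<\frac12$ for all~$i$. The points $y_i=\rho(x_i)$ have pairwise disjoint supports in $K$ and the same image under~$g$. Moreover $h(y_i)\le t=h(y_1)$, and $u(y_i)+t\,v(y_i)$ does not depend on~$i$. This contradicts the property of $h,u,v$ given by Theorem~\ref{thm:rays}.
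\end{proof}

The proof of Theorem~\ref{thm:main} is now complete.

\section{The topological Tverberg conjecture in dimension six}\label{sec:six}

Theorem~\ref{thm:small} yields maps for which each face of a Tverberg partition has at least $b_1+1$ vertices. Counting vertices, as in the constraint method~\cite{bfz1,gromov}, we get an almost $r$-embedding $\Delta_N\longrightarrow\R^d$ for $N=r(d+1-\lceil d/q\rceil)-2$. If $r$ is not a prime power, this disproves the topological Tverberg conjecture for $d=r+1$. By Corollary~\ref{cor:critical} the balanced tuple with sum $(r-1)d$ is prescribable when $d\le r$, so in that range a construction has to use that the simplex is small. Theorem~\ref{thm:rays} allows this with a different choice of forbidden positions.

\begin{theorem}\label{thm:six}
If $r$ is not a prime power and $d\ge6$, then there is a map $\Delta_{(r-1)(d+1)}\longrightarrow\R^d$ without a Tverberg partition.
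\end{theorem}

Let $V_0,\dots,V_3$ be disjoint sets of $r$ vertices each. Let $K=V_0*\dots*V_3$, and let $g\colon K\longrightarrow\Delta_3$ send $V_j$ to the $j$-th vertex. We take $k=m=3$ and $a=2$. Let $C=[0,\infty)^2$, and fix pairwise linearly independent vectors $c_1,\dots,c_{2r-5}\in C$.

Call an element of a large set $S$ \emph{isolated} if it is disjoint from all other elements of~$S$. If $|S|=r$, all elements are isolated. If $|S|>r$, some element is not isolated, because $|V_j|=r$. A \emph{pattern} on $S$ consists of a set $A$ of isolated elements and of subspaces $L_\sigma\subseteq\R^2$ for $\sigma\in A$, such that each $L_\sigma$ is $\{0\}$ or one of the lines $\R c_j$, no line is used twice, and
\[
\sum_{\sigma\in A}\operatorname{codim}L_\sigma\ge5 .
\]
Let $B(S)$ be the set of all $w\colon S\longrightarrow\R^2$ for which there are a pattern on $S$ and a point $z\in\R^2$ with
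\begin{equation}\label{eq:bad}
z-w(\sigma)\in L_\sigma\ \text{ for all }\sigma\in A\qquad\text{and}\qquad z-w(\sigma)\in C\ \text{ for all }\sigma\in S .
\end{equation}

\begin{lemma}\label{lem:six}
The sets $B(S)$ are finite unions of closed polyhedral cones and satisfy \textup{(A)}, \textup{(B)}, and \textup{(C)} with $k=m=3$. If $r$ is not a prime power, then a coherent family exists.
\end{lemma}

\begin{proof}
The subspaces $L_\sigma$ of a pattern intersect in $\{0\}$, even if one of them is omitted. Hence the functions $w\in(\R^2)^{F_\alpha}$ for which some $z$ satisfies the first half of~\eqref{eq:bad} form a linear subspace $W$ of codimension $\sum\operatorname{codim}L_\sigma-2\ge3$. On $W$ the point $z$ is unique and depends linearly on~$w$. This proves the first claim and~(A).

The subspace $W$ determines the pattern. Indeed, the functions in $W$ that vanish outside of a single element $\sigma$ form a copy of $L_\sigma$ if $\sigma\in A$, and of $\R^2$ otherwise. So the functions $w$ for which $w|_S\in B(S)$ and $w|_T\in B(T)$ are witnessed by different patterns form a set of codimension at least four. If both are witnessed by the same pattern, then the two points $z$ agree and the elements of $A$ are isolated in $S\cup T$. In that case $w|_{S\cup T}\in B(S\cup T)$. This proves~(B).

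For $S'\le S$, the surjection $S\longrightarrow S'$ maps isolated elements injectively to isolated elements. Therefore a function on $S'$ that lies in $B(S)$ also lies in $B(S')$. This proves~(C).

For $|S|=r$ the space $Y(S)$ is a copy of one $\Sym_r$-invariant open set $U\subseteq(\R^2)^r$, which is simply connected by~(A). We claim that $U$ contains every $w$ whose set of values is $\{(0,0),(1,-1)\}$. Suppose that such a $w$ satisfies~\eqref{eq:bad}. Since $\pm(1,-1)\notin C$, the point $z$ is not a value of~$w$. So all $L_\sigma$ are lines, there are at least five of them, and each contains one of the two nonzero vectors $z$ and $z-(1,-1)$. This is impossible, which proves the claim. Lemma~\ref{lem:transfer} now gives an equivariant map $|\widetilde P_r|\longrightarrow U$, and thus a map~$G_r$.

Write $\xi$ as in~\eqref{eq:point}, and let $\chi_i$ be the indicator function of the elements of $S_i$ that are not isolated. Define
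\[
H_S(\xi)=\Lambda_r(\xi)\,G_r(\xi)+c\cdot(1,1),\qquad\text{where}\quad c=\sum_i\lambda_i\chi_i\ge0
\]
and the first term is zero if $\Lambda_r(\xi)=0$. These maps are continuous, and $H_S$ extends $H_{S'}$ for $S'\le S$. By (C) it suffices to show that $H_S(\xi)\notin B(S_l)$. Suppose that it satisfies~\eqref{eq:bad} for a pattern on $S_l$ and a point~$z$. The function $c$ vanishes on isolated elements of $S_l$, and $(1,1)\in C$. Hence the first term $\Lambda_r(\xi)G_r(\xi)$ satisfies~\eqref{eq:bad} with the same pattern and the same~$z$. If $\Lambda_r(\xi)>0$, this contradicts $G_r(\xi)\in U$ and~(C). If $\Lambda_r(\xi)=0$, it forces $z=0$. But then $|S_l|>r$, so $c(\sigma)>0$ for some $\sigma\in S_l$, and $z-H_S(\xi)(\sigma)\notin C$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:six}]
Let $h,u,v$ be given by Theorem~\ref{thm:rays} and Lemma~\ref{lem:six}. Extend them continuously to the simplex $\Delta_V$ on $V=V_0\cup\dots\cup V_3$, and extend $g$ to an affine map from $\Delta_V$ to the standard simplex $\Delta_3\subseteq\R^4$. Let $M=\max h$. For $x\in\Delta_V$ and $t\ge h(x)$ put
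\[
\gamma(x,t)=u(x)+\min\{t,M\}\,v(x).
\]
This function is bounded.

Consider the orthant $\mathcal O=\R_{\ge0}^V\times\R_{\ge0}^{r-1}\times\R_{\ge0}^{2r-5}$. It has $7r-6$ coordinates, so it is the cone over $\Delta_{7(r-1)}$. Write its points as $(\mu x,s,\omega)$ with $\mu\ge0$ and $x\in\Delta_V$, and let $|s|$ be the sum of the entries of~$s$. Define $\Phi\colon\mathcal O\longrightarrow\R^4\times\R^2\times\R$ by
\[
\Phi(\mu x,s,\omega)=\Big(\mu\,g(x),\ \ \mu\,\gamma\big(x,h(x)+\tfrac{|s|}{\mu}\big)+\sum_j\omega_jc_j,\ \ \mu\,h(x)+|s|\Big),
\]
where the terms with a factor $\mu$ are zero for $\mu=0$. This map is continuous and positively homogeneous. We claim that $\Phi$ does not identify $r$ nonzero points $(\mu_ix_i,s^i,\omega^i)$ with pairwise disjoint supports.

Suppose that it does. The first four coordinates show that all $\mu_i$ have the same value~$\mu$. Since $s$ has only $r-1$ entries, some $s^i$ is zero. Let $J_i$ be the support of~$\omega^i$. These sets are pairwise disjoint, so
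\begin{equation}\label{eq:count}
\sum_{i=1}^r(2-|J_i|)\ge5 .
\end{equation}

If $\mu=0$, the last coordinate shows that all $s^i$ are zero. Then all $J_i$ are nonempty, and by~\eqref{eq:count} at least two of them are singletons. So two of the $c_j$ are parallel, a contradiction.

If $\mu>0$, we may assume $\mu=1$. All $x_i$ have the same image under $g$, so their supports $\sigma_i$ meet the same sets~$V_j$. Since $|V_j|=r$, each $\sigma_i$ has at most one vertex in each $V_j$, and thus $x_i\in K$. The common last coordinate is $t=h(x_i)+|s^i|$. As some $s^i$ is zero, $t=\max_ih(x_i)\le M$. Put $w(\sigma_i)=u(x_i)+t\,v(x_i)$, and let $z\in\R^2$ be the common middle component of the images. Then
\[
z-w(\sigma_i)=\sum_{j\in J_i}\omega^i_jc_j\ \in C .
\]
By~\eqref{eq:count}, the faces $\sigma_i$ with $|J_i|\le1$ and the subspaces spanned by $\{c_j\: |\: j\in J_i\}$ form a pattern. Hence $w\in B(\{\sigma_1,\dots,\sigma_r\})$, contrary to Theorem~\ref{thm:rays}. The claim follows.

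For $d>6$ we use the standard step of raising the dimension (see~\cite{longueville}) $d-6$ times: add $r-1$ coordinates to $\mathcal O$, and append their sum to $\Phi$ as a new coordinate. The claim persists, because the new coordinate vanishes for one of any $r$ points with pairwise disjoint supports, and hence for all of them if they have the same image. Now $\mathcal O$ is the cone over $\Delta_{(r-1)(d+1)}$, and $\Phi$ takes values in~$\R^{d+1}$.

Let $\ell$ be the linear functional on $\R^{d+1}$ with a large positive coefficient on each of the first four coordinates and coefficient one on the others. Since $\gamma$ and $h$ are bounded, $\ell\circ\Phi$ is positive on $\mathcal O\setminus\{0\}$. So $f=\Phi/(\ell\circ\Phi)$ maps $\Delta_{(r-1)(d+1)}$ to the affine hyperplane $\ell^{-1}(1)\cong\R^d$. After rescaling, a Tverberg partition for $f$ would contradict the claim.
\end{proof}

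The proof uses three dimensions for the base simplex, where it needs simply connected spaces, two for the positions, and one for time. It leaves the lowest dimensions open.

\begin{problem}
Let $r$ not be a prime power. For which $d\in\{2,3,4,5\}$ is there a map $\Delta_{(r-1)(d+1)}\longrightarrow\R^d$ without a Tverberg partition?
\end{problem}

\end{document}
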